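\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Small zeros of ternary quadratic congruences]{On Small Zeros of Ternary Quadratic Congruences and Short Character Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be odd, and let $Q$ be an integral ternary quadratic form whose determinant is coprime to $q$. We show that $Q(x)\equiv0\pmod q$ has a solution $x\in\Z^3$ with
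\[ 0<|x|\ll q^{51/82}. \]
This lowers Heath-Brown's exponent $5/8$. The main step is a power saving for $\sum\chi(Q(x))$ over the cube $[-H,H]^3$, valid for every odd squarefree conductor $q$ once $H\ge q^{10/41}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd positive integer, and let $B$ be a symmetric $3\times3$ integer matrix with $(\det B,q)=1$. Write $Q(x)=x^TBx$ and $B(x,y)=x^TBy$. We are concerned with
\[ m(Q,q)=\min\{|x|:x\in\Z^3\setminus\{0\},\ Q(x)\equiv0\pmod q\}, \]
where $|x|$ is the Euclidean length, and we want bounds that are uniform in $Q$. Forms with odd cross coefficients are covered by doubling them.

\subsection{Small zeros}

Schinzel, Schlickewei and Schmidt \cite{SSS} proved $m(Q,q)\ll q^{2/3}$ with no condition on the determinant, and in that generality the exponent is sharp. Under the coprimality condition the expected bound is $q^{1/2+\epsilon}$. The form $x_1^2+x_2^2+x_3^2$ shows that the exponent cannot be less than $1/2$. To our knowledge, the best previous result is the following \cite{HB16}.

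\begin{thm}[Heath-Brown]\label{thm:HB}
For every $\epsilon>0$ one has $m(Q,q)\ll_\epsilon q^{5/8+\epsilon}$.
\end{thm}

We do not reach the exponent $1/2$, but we show that $5/8$ is not the true one.

\begin{thm}\label{thm:zero}
If $q$ is odd and $(\det B,q)=1$, then
\[ m(Q,q)\ll q^{51/82}=q^{5/8-1/328}, \]
with an absolute implied constant.
\end{thm}

\subsection{Character sums over ternary forms}

Theorem \ref{thm:HB} rests on a Burgess bound for $\chi$ evaluated at a binary quadratic form, due to Chang \cite{Chang} for primes and to Heath-Brown for squarefree moduli. That bound needs both variables to have length $q^{1/4+\epsilon}$, and $5/8=\frac12(1+\frac14)$. We get below this length by using the third variable. Put $\cB(H)=[-H,H]^3\cap\Z^3$.

\begin{thm}\label{thm:char}
There is an absolute constant $\delta>0$ with the following property. If $q$ is odd and squarefree, $(\det B,q)=1$, $\chi$ is a primitive character modulo $q$, and $H\ge q^{10/41}$, then
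\[ \sum_{x\in\cB(H)}\chi(Q(x))\ll H^3q^{-\delta}. \]
\end{thm}

Following Burgess \cite{Burgess}, one replaces $x$ by $x+su$ and regards $Q(x+su)/Q(u)$ as a monic quadratic polynomial in $s$. Cancellation follows if these polynomials are spread over more than $q^{1+\epsilon}$ of the $q^2$ possibilities. In two variables there are only $H^4$ pairs $(x,u)$. In three variables there are $H^6$, but different pairs may give the same polynomial. The task is therefore to bound the number of solutions of
\begin{equation}\label{eq:coll}
\frac{B(x,u)}{Q(u)}\equiv\frac{B(x',u')}{Q(u')},\qquad \frac{Q(x)}{Q(u)}\equiv\frac{Q(x')}{Q(u')}\pmod q.
\end{equation}

For fixed $u,u'$ the first congruence defines a lattice. We study it through its successive minima, as Konyagin \cite{Kon} did in his work on Burgess bounds. We count zeros of the second congruence by covering the lattice with planes, a device familiar from the study of rational points (see \cite{HB02}). The resulting bound is poor when the lattice contains a very dense hyperplane. We show that this happens often only if $Q$ is proportional, modulo a large divisor of $q$, to a form with small coefficients, and we choose the directions $u$ accordingly.

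\medskip
Section \ref{sec:count} collects elementary counting lemmas. Section \ref{sec:pair} bounds the number of solutions of \eqref{eq:coll} for one pair of directions. The directions are chosen in Section \ref{sec:dir}, and the bound is averaged over them in Section \ref{sec:avg}. Section \ref{sec:proofs} deduces Theorems \ref{thm:char} and \ref{thm:zero}; both deductions follow \cite{HB16}. Section \ref{sec:open} records what remains open.

\section{Zeros of Polynomials in Boxes}\label{sec:count}

Until the proof of Theorem \ref{thm:zero}, the modulus $q$ is odd, squarefree and large, and $p$ denotes a prime factor of $q$. Put $K=\lfloor q^\kappa\rfloor$, where $\kappa>0$ is a sufficiently small absolute constant. We write $X\lesssim Y$ if $X\ll_\kappa K^CY$ for an absolute constant $C$ that does not depend on $\kappa$. This notation absorbs dyadic decompositions, and sums over the divisors of a nonzero integer of size $q^{O(1)}$. The \emph{content} of an integer vector is the greatest common divisor of its entries. The \emph{height} of a reduced fraction $a/b$ is $\max(|a|,|b|)$.

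\begin{lem}\label{lem:SZ}
Let $m$ be squarefree. Let $P$ be an integer polynomial of degree at most $2$ in at most $4$ variables, which is nonzero modulo every prime factor of $m$. In a product of intervals, each containing at least $L\ge1$ integers, the proportion of points with $m\mid P(x)$ is $\ll_\epsilon m^\epsilon(1/L+1/m)$. Consequently the proportion with $(P(x),m)>K$ is $\ll_\epsilon m^\epsilon(1/L+1/K)$.
\end{lem}

\begin{proof}
We induct on the number of variables, the case of constants being trivial. Choose $P'$ congruent, modulo each prime factor of $m$, to the leading coefficient of the reduction of $P$ in the last variable. For $e\mid m$, the other variables satisfy $(P',m)=e$ with frequency $\ll m^\epsilon(1/L+1/e)$. For each such choice, the last variable gives a zero with frequency $\ll2^{\omega(m)}(1/L+e/m)$. Multiply, and sum over $e$. The second assertion follows by summing over the divisors of $m$ that exceed $K$.
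\end{proof}

\begin{lem}\label{lem:rep}
Let $P$ be an integral ternary quadratic form of rank at least $2$, and let $N\ne0$. If $h\ge1$, and $h$ and the coefficients of $P$ are of size $q^{O(1)}$, then $P(x)=N$ has $\lesssim h$ solutions in $\cB(h)$.
\end{lem}

\begin{proof}
After a bounded unimodular substitution, $P(x_1,x_2,0)$ is nonsingular. For fixed $x_3$, completing squares gives an equation $X^2-\Delta Y^2=N'(x_3)$ in integers of size $q^{O(1)}$. Here $\Delta\ne0$, and $N'$ is a nonzero polynomial of degree at most $2$. When $N'(x_3)\ne0$ there are $O_\epsilon(q^\epsilon)$ solutions, by the classical divisor bound for binary quadratic forms. Each of the at most two other values of $x_3$ gives $O(h)$ solutions.
\end{proof}

We use the following standard facts on lattices of bounded rank \cite{Cassels}. A Minkowski reduced basis $e_i$ has $|e_i|\asymp\lambda_i$, the successive minima, with equality for $i\le2$. It also satisfies $\prod|e_i|\asymp\det$ and $|\sum X_ie_i|\asymp\max|X_ie_i|$. The dual lattice has minima $\asymp1/\lambda_i$. The ball of radius $\rho$ about $0$ contains $\asymp\prod(1+\rho/\lambda_i)$ lattice points. In particular, if every sublattice of rank $j\ge2$ has determinant at least $\Delta_j$, then the lattice points of this ball lie on
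\begin{equation}\label{eq:lines}
\ll1+\sum_{j\ge2}\rho^j/\Delta_j
\end{equation}
lines through $0$.

\section{Solutions for a Fixed Pair of Directions}\label{sec:pair}

In this section and the next two we assume
\[ q^{10/41}\le H\le q^{3/5},\qquad\text{and put}\qquad Z_0=H^6/q,\qquad J=q^{1/4000}. \]
A \emph{direction} is a vector $u=tw$ with $|u|\le H$, where $w\in\Z^3$ is primitive, $t\ge1$ is an integer, and $(Q(u),q)=1$. Put $\Delta(x,w)=B(x,w)^2-Q(x)Q(w)$. Call $x\in\cB(H)$ \emph{admissible} for $u$ if $x\times w$ is nonzero and has content at most $K$, and $(\Delta(x,w),q)\le K$.

Fix directions $u=tw$ and $u'=t'w'$. A \emph{solution} is a vector $X=(x,x')\in\Z^6$ satisfying \eqref{eq:coll}, with $x$ admissible for $u$ and $x'$ admissible for $u'$. Let $Z(u,u')$ be the number of solutions.

Let $U$ be $(u,u')$ divided by its content, and put $G=3H/|U|\ge1$. The form
\[ F(X)=Q(u')Q(x)-Q(u)Q(x') \]
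is nonsingular modulo every $p$, and $F(U)=0$. Writing $F(\cdot,\cdot)$ for its bilinear form, let
\[ \cL=\{X\in\Z^6:F(X,U)\equiv0\pmod q\}. \]
This lattice has determinant $q$, and \eqref{eq:coll} says that $X\in\cL$ and $q\mid F(X)$. Let $\Gamma$ be the intersection of $\cL$ with the real span of those of its points that lie within $3H$ of $\R U$. Denote the rank of $\Gamma$ by $r+1$.

For a lattice $\Sigma$, let $d(\Sigma)$ be the largest divisor of $q$ modulo which $F$ vanishes on $\Sigma$. Define
\begin{equation}\label{eq:D}
\cD=\max_\Sigma\frac{H^3d(\Sigma)}{q\det\Sigma}.
\end{equation}
Here $\Sigma$ runs over the primitive sublattices of $\Z^6$ of rank $3$ that contain $U$, a solution, and three independent vectors of length at most $4H$. If there are none, put $\cD=0$.

Suppose that $r=4$. Let $n^*\in\Z^6$ be a primitive normal vector to $\Gamma$, and let $e$ be the index of $\Gamma$ in $\Z^6\cap(n^*)^\perp$. Then $e\mid q$. The vector $n=en^*$ satisfies
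\begin{equation}\label{eq:n}
|n|=\det\Gamma,\qquad n\equiv\mu\,\bigl(Q(u')Bu,\,-Q(u)Bu'\bigr)\pmod q,
\end{equation}
for some $\mu$ with $(\mu,q)=e$.

\begin{prop}\label{prop:pair}
We have
\[ Z(u,u')\lesssim Z_0/J+GZ_0^{4/5}+J^3\cD+Y_3+Y_4+Y_4', \]
where $Y_3=G^{1/2}H^2(\det\Gamma)^{-1/2}$ if $r=3$, and
\[ Y_4=G^{1/3}\Bigl(\frac{H^5}{|n|}\Bigr)^{2/3},\qquad Y_4'=\frac{H^{20/3}}{qG^{1/3}|n|^{1/3}|n^*|} \]
if $r=4$ and $e<q$. In all other cases these terms are zero.
\end{prop}

\begin{proof}
Let $\Lambda=\cL/\Z U$, realized as the orthogonal projection of $\cL$ along $U$, scaled by $1/(3H)$. The form $F$ modulo $q$ descends to $\Lambda$, and solutions map to nonzero points of the unit ball. Each point has $O(G)$ preimages among the solutions. If the image of $(x,x')$ is divisible by $k$ in $\Lambda$, then $k$ divides $x\times w$, so $k\le K$. Hence
\[ Z(u,u')\lesssim G\,\nu(\Lambda), \]
where $\nu(\Lambda')$ is the number of lines through $0$ in $\Lambda'$ that contain the image of a solution.

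Call a primitive sublattice of $\Lambda$ \emph{full} if its points in the unit ball span it over $\R$, and call it a \emph{plane} if it has rank $2$. Put $V(\Lambda')=1/\det\Lambda'$. If $\Lambda'$ has rank $j$ and preimage $\Gamma'\subset\cL$, then
\begin{equation}\label{eq:V}
V(\Lambda')=\frac{(3H)^{j+1}}{G\det\Gamma'}.
\end{equation}
When a full lattice $\Lambda'$ of rank $j$ is under discussion, we write $V=V(\Lambda')$, take a reduced basis $e_i$, and put $L_i=1/|e_i|$. Thus $L_1\ge\dots\ge L_j\gg1$ and $V\asymp\prod L_i$. Every point of $\Lambda'$ in the unit ball lies in a plane $S\subset\Lambda'$ with
\begin{equation}\label{eq:cover}
V(S)\gg V^{1/(j-1)}.
\end{equation}
This follows from Minkowski's theorem in the quotient by the line through that point. Below we consider only planes containing the image of a solution.

\medskip\noindent\emph{Rank two.} Let $S$ be a plane. The zeros of $F$ in $S$ lie in at most $2^{\omega(q)}$ sublattices of index $q/d(S)$. By \eqref{eq:lines},
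\begin{equation}\label{eq:rank2}
\nu(S)\lesssim1+a(S),
\end{equation}
where $a(S)=V(S)d(S)/q$ if $S$ is full and $a(S)=0$ otherwise. Suppose that $S$ is full, and that its preimage has index $i$ in its saturation $\Sigma\subset\Z^6$. Then $d(S)\le i\,d(\Sigma)$, and $\Sigma$ occurs in \eqref{eq:D}. So \eqref{eq:V} gives $a(S)\ll\cD/G$. This settles the case $r\le2$.

\medskip\noindent\emph{Rank three.} We claim that every full $\Lambda'$ of rank $3$ satisfies
\begin{equation}\label{eq:rank3}
\nu(\Lambda')\lesssim V^{1/2}+\cD/G+H^4/(Gq).
\end{equation}
Put $d_0=d(\Lambda')$. Modulo $p\mid d_0$, the preimage of $\Lambda'$ spans a totally isotropic subspace of $\F_p^6$, which has dimension at most $3$. Since the preimage has rank $4$, its determinant is at least $d_0$. Thus
\begin{equation}\label{eq:content}
V(\Lambda')\,d(\Lambda')\ll H^4/G.
\end{equation}
This inequality does not use fullness.

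Use either \eqref{eq:cover} or the planes through $e_1$. The points in the unit ball are then covered by planes with $V(S)\gg A_0=\max(V^{1/2},L_1)$. A plane corresponds to a primitive dual vector $\xi$ of length $V/V(S)$. The dual minima are $\asymp L_3,L_2,L_1$, so there are $O(V^{1/2})$ such planes.

Consider those with $V(S)\asymp A\gg A_0$ and $d(S)=d_0d$. Modulo $p\mid d$, the vector $\xi$ is a linear factor of a nonzero quadratic form. Hence $\xi$ lies in one of at most $2^{\omega(q)}$ lattices $\Z\xi_0+d(\Lambda')^*$. By \eqref{eq:lines}, the number of these planes is
\[ \lesssim1+\frac{(V/A)^2}{dL_2L_3}+\frac{(V/A)^3}{d^2V}\ll1+\frac V{Ad}. \]
Each has $a(S)\ll\min(\cD/G,Ad_0d/q)$, so together they give $\sum a(S)\lesssim\cD/G+Vd_0/q$. Now \eqref{eq:rank2} and \eqref{eq:content} prove \eqref{eq:rank3}, and with it the case $r=3$.

\medskip\noindent\emph{Rank four.} Let $r=4$ and $\Lambda'=\Gamma/\Z U$, so that $V\asymp H^5/(G|n|)$. If $e=q$, the trivial bound $Z(u,u')\ll GV\ll H^5/q$ suffices. Otherwise put $m=q/e$. Modulo $p\mid m$, the lattice $\Lambda'$ reduces to $U^\perp/U$, where $\perp$ refers to $F$. So $F$ is nonsingular on $\Lambda'$ modulo $p$. It is enough to show that
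\begin{equation}\label{eq:rank4}
\nu(\Lambda')\lesssim V^{2/3}+\cD/G+V^{4/3}/m.
\end{equation}

Fix a primitive $Y\in\Lambda'$ of length $\asymp1/\ell$. Consider the full planes $S\ni Y$ with $V(S)\asymp\ell\ell'$ and $(d(S),m)=d$, where $\ell,\ell'\gg1$. A point of a nonsingular quadric surface lies on at most two of its lines. Hence the generator of $S/\Z Y$ lies in one of at most $2^{\omega(q)}$ lattices $\Z\xi_0+d(\Lambda'/\Z Y)$. All sublattices of $\Lambda'/\Z Y$ have determinant $\gg\ell/V$, so \eqref{eq:lines} allows $\lesssim1+V/(\ell\ell'^2d)$ planes. Each has $a(S)\ll\ell\ell'd/m$. Summing over $d$, we get
\begin{equation}\label{eq:pencil}
\sum_{S\ni Y,\ V(S)\asymp\ell\ell'}a(S)\lesssim\min(\ell\ell',\cD/G)+V/m.
\end{equation}
If $L_1\ge V^{1/3}$, then $O(V/L_1)$ planes through $e_1$ cover the points in the unit ball, and \eqref{eq:rank4} follows.

Assume now that $L_1<V^{1/3}$, and use coordinates in the basis $e_i$. The form $F$ is nonzero modulo $p\mid m$ on every coordinate hyperplane. By Lemma \ref{lem:SZ}, these hyperplanes contain $\lesssim L_1L_2+V/m$ zeros in the unit ball, which is acceptable. By \eqref{eq:cover}, the other zeros lie in planes with $V(S)\gg V^{1/3}$ that are not contained in a coordinate hyperplane.

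The Pl\"ucker coordinates of such a plane satisfy
\[ p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0,\qquad p_{ij}\ll P_{ij}:=L_iL_jV^{-1/3}\le V^{1/3}. \]
Each of the three products is $O(V^{1/3})$. A given nonzero value of a product arises in $\lesssim1$ ways, and the value zero in $O(V^{1/3})$ ways. This gives $\lesssim V^{2/3}$ planes for which some product is nonzero. If all three vanish, the pairs $ij$ with $p_{ij}\ne0$ either share an index or all omit an index. The latter is excluded, as it puts $S$ in a coordinate hyperplane. A shared index $i$ gives
\[ \ll\prod_{j\ne i}(1+P_{ij})\ll V^{2/3}+L_i^2\ll V^{2/3} \]
planes. So there are $\lesssim V^{2/3}$ planes in all.

It remains to sum $a(S)$ over the full ones. Suppose the minima of $S$ are $\asymp1/\ell$ and $\asymp1/\ell'$, with $\ell\ge\ell'$. Then $\ell\ll L_1$ and $\ell\ell'\gg V^{1/3}$. Also $\ell'\ll L_4$, because the fourth coordinate does not vanish on $S$. The number of possible shortest vectors $Y$ is therefore
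\[ \ll\prod_{i=1}^4\Bigl(1+\frac{L_i}\ell\Bigr)\ll\frac{L_1L_2+V/\ell^2}{\ell\ell'}\ll\frac{V^{2/3}}{\ell\ell'}\ll V^{1/3}. \]
By \eqref{eq:pencil} we get $\sum a(S)\lesssim V^{2/3}+V^{4/3}/m$, which proves \eqref{eq:rank4}.

\medskip\noindent\emph{Rank five.} Here $\Lambda$ is full and $V\asymp Z_0/G$. Suppose first that $L_3\ge J$. Fix the last two coordinates, and apply Lemma \ref{lem:SZ} to the first three with modulus $q/d(\Z e_1+\Z e_2+\Z e_3)$. Together with \eqref{eq:content}, this gives
\[ G\nu(\Lambda)\lesssim\frac{Z_0}J+\frac{H^4L_4L_5}q\ll\frac{Z_0}J+\frac{H^4Z_0^{2/5}}q\ll\frac{Z_0}J. \]
If $L_3<J$, cover the points in the unit ball by the $O(L_3L_4L_5)=O(J^3)$ full lattices $\Lambda'$ of rank $3$ that contain $e_1,e_2$. They satisfy $\sum V(\Lambda')\ll V$ and $V(\Lambda')\gg L_1L_2\gg V^{2/5}$. Hence \eqref{eq:rank3} yields
\[ G\nu(\Lambda)\lesssim GV^{4/5}+J^3(\cD+H^4/q). \]
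Since $J^3H^4/q\le Z_0/J$, the proposition follows.
\end{proof}

\section{The Choice of Directions}\label{sec:dir}

For $K\le h\le q$, let $W_0(h)$ be the set of primitive $w\in\cB(h)$ with $|w|\ge h/K$ and $(Q(w),q)=1$.

\begin{lem}\label{lem:W0}
We have $|W_0(h)|\gg_\epsilon h^3q^{-\epsilon}$.
\end{lem}

\begin{proof}
For $d\mid q$ the form $Q$ has $d^2$ zeros modulo $d$. So $d\mid Q(w)$ for $8h^3/d+O(h^2q^\epsilon)$ vectors in $\cB(h)$; when $d>h$ this follows from Lemma \ref{lem:SZ}. By inclusion--exclusion, $\gg h^3/\log q$ vectors have $(Q(w),q)=1$. For small $\epsilon$, almost all of them have content at most $q^\epsilon$ and length at least $hq^\epsilon/K$. Divide these by their contents.
\end{proof}

Put
\[ h_0=q^{1/39},\qquad h_1=H/K^2,\qquad R=q^{3/2+1/1000}H^{-4}. \]
From $H\ge q^{10/41}$ one checks that
\begin{equation}\label{eq:num}
R^2\le qh_0^2,\qquad(Rh_0^2/H)^3\le q^{1-1/1000},\qquad H^2/h_0\le Z_0q^{-1/800}.
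\end{equation}

In view of \eqref{eq:n}, we introduce the lattices $\cN(w)=\Z Bw+q\Z^3$. The cross product of two vectors of $\cN(w)$ is divisible by $q$, and the determinant of three is divisible by $q^2$. Let $\sigma(w,w')$ be the least length of a vector $(n_1,n_2)$ with
\[ n_1\in\cN(w)\setminus\{0\},\qquad n_2\in\cN(w')\setminus\{0\},\qquad\ip{n_1}w+\ip{n_2}{w'}=0. \]

\begin{prop}\label{prop:dir}
There are $h\in\{h_0,h_1\}$ and $W\subset W_0(h)$ with $|W|\ge|W_0(h)|/2$ such that
\begin{equation}\label{eq:sigma}
\frac1{|W|^2}\sum_{w,w'\in W}\sigma(w,w')^{-2/3}\lesssim\Bigl(\frac H{hR}\Bigr)^{2/3}.
\end{equation}
If $h=h_1$, then moreover $H\le q^{1/3}$, and for $w\in W$ every nonzero vector of $\cN(w)$ either has length $\gtrsim H^2q^{1/30}$ or is a multiple of a primitive integer vector of length $\gtrsim H$.
\end{prop}

\begin{proof}
Let $W'$ be the set of $w\in W_0(h_0)$ for which $\cN(w)$ contains a nonzero vector $n(w)$ of length at most $Rh_0/H$. If $|W'|\le|W_0(h_0)|/2$, take $h=h_0$ and $W=W_0(h_0)\setminus W'$. So assume that $W'$ is larger than this.

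\medskip\noindent\emph{Step 1: a form with small coefficients.} We have $\ip{n(w)}{w'}\equiv\mu_wB(w,w')\pmod q$ for some $\mu_w$. By the symmetry of $B$, the identity
\begin{equation}\label{eq:cyc}
\ip{n(v)}w\ip{n(w)}{w'}\ip{n(w')}v=\ip{n(w)}v\ip{n(w')}w\ip{n(v)}{w'}
\end{equation}
holds modulo $q$ for $v,w,w'\in W'$. By \eqref{eq:num} both sides are $o(q)$, so it holds in $\Z$.

A nonzero vector is orthogonal to only $O(h_0^2)$ points of $\cB(h_0)$. By averaging, we can fix $v\in W'$ so that
\[ s(w)=\ip{n(v)}w/\ip{n(w)}v \]
is defined and nonzero on a set $W''\subset W'$ that omits $O(h_0^2)$ elements. On $W''$, equation \eqref{eq:cyc} says that $\ip{s(w)n(w)}{w'}$ is symmetric in $w,w'$. Pairing with three independent elements of $W''$, we see that $w\mapsto s(w)n(w)$ is given by a symmetric rational matrix. Scale it to a primitive integer matrix $B_1$, and let $\|B_1\|\le q^{O(1)}$ be the largest absolute value of an entry. Then $n(w)$ is parallel to $B_1w$ for $w\in W''$.

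Let $b$ be the product of the primes $p$ modulo which $B_1$ is not a scalar multiple of $B$. Modulo such a prime, some coordinate of $B_1w\times Bw$ is a nonzero quadratic form in $w$. Let $b_w$ be the largest divisor of $b$ that divides $B_1w\times Bw$. By Lemma \ref{lem:SZ} and the Chinese remainder theorem, $b_w\le K$ outside a proportion $O(q^\epsilon/K)$ of $\cB(h)$, for either value of $h$. A vector of $\cN(w)$ parallel to $B_1w$ must be divisible by $b/b_w$. Taking $w\in W''$ with $b_w\le K$, we get $b\le KRh_0/H<q$. Thus $B_1$ is a nonzero multiple of $B$ modulo some $p$. It follows that $\det B_1\ne0$, and that $Q_1(w)=w^TB_1w$ does not vanish on $W_0(h)$.

For primitive $w$, the content $c_w$ of $B_1w$ divides $\det B_1$. The condition $c\mid B_1w$ confines $w$ to a lattice of index at least $c$, which has $O(h^3/c+h^2)$ points in $\cB(h)$. Call $w\in W_0(h)$ \emph{typical} if
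\[ b_w\le K,\qquad c_w\le K,\qquad|B_1w|\ge h\|B_1\|/K. \]
All but $O(h^3q^\epsilon/K)$ elements of $W_0(h)$ are typical. Put $E=b\|B_1\|$. For typical $w$, a nonzero $n_1\in\cN(w)$ parallel to $B_1w$ satisfies
\begin{equation}\label{eq:par}
n_1=\frac{kb}{b_wc_w}B_1w,\qquad k\in\Z\setminus\{0\},\qquad|n_1|\gtrsim|k|Eh.
\end{equation}
Applying this to $n(w)$ for a typical $w\in W''$ gives $E\lesssim R/H$.

\medskip\noindent\emph{Step 2: the average.} For either value of $h$, let $W$ be the set of typical elements. Note that $bB_1w\in\cN(w)$. Taking cross products shows that a vector of $\cN(w)$ not parallel to $B_1w$ has length $\gg q/(Eh)$.

Suppose instead that both $n_1$ and $n_2$ in the definition of $\sigma(w,w')$ have the shape \eqref{eq:par}, with integers $k,k'$. Then
\[ \frac{kQ_1(w)}{b_wc_w}=-\frac{k'Q_1(w')}{b_{w'}c_{w'}}. \]
Hence $\sigma(w,w')\gtrsim Eh\rho$, where $\rho$ is the height of $Q_1(w')/Q_1(w)$. The denominator of this fraction divides $Q_1(w)$, so for fixed $w$ the condition $\rho\le A$ leaves $\lesssim A$ values of $Q_1(w')$. By Lemma \ref{lem:rep}, it holds for a proportion $\lesssim A/h^2$ of $w'\in W$. The mean of $\rho^{-2/3}$ is therefore $\lesssim h^{-4/3}$, and the left side of \eqref{eq:sigma} is
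\[ \lesssim(Eh/q)^{2/3}+(Eh^3)^{-2/3}. \]
Thus \eqref{eq:sigma} holds provided that
\begin{equation}\label{eq:window}
R/H\lesssim Eh^2\lesssim qH/R.
\end{equation}

If $E\ge R/(Hh_0^2)$, take $h=h_0$. The upper bound in \eqref{eq:window} follows from $E\lesssim R/H$ and $R^2h_0^2\le qh_0^4\le qH^2$.

If $E<R/(Hh_0^2)$, take $h=h_1$. The lower bound in \eqref{eq:window} follows from $R\le H^3$, and the upper bound from $R^2\le qh_0^2$. Since $E\ge1$, we have $H\le R$, and so $H\le q^{1/3}$. Finally $q/(Eh)\ge qh_0^2/R\ge H^2q^{1/30}$ and $|B_1w|/c_w\gtrsim H$, which gives the last assertion.
\end{proof}

When $h=h_0$ we shall also need to turn certain congruences into equations.

\begin{lem}\label{lem:lift}
Let $d\mid q$ with $d\ge h_0^{31}$. There is an integral symmetric matrix $B_d$, of rank at least $2$ and with entries $O(h_0^{25})$, having the following property. If $N$ is an integral symmetric matrix with $\|N\|\le h_0^5$ and $d\mid\tr(BN)$, then $\tr(B_dN)=0$.
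\end{lem}

\begin{proof}
Consider the equations $\tr(CN)=0$, for all such $N$, in the six entries of a symmetric matrix $C$. They have the nonzero solution $B$ modulo each $p\mid d$. So every $6\times6$ minor of the system is divisible by $d$. Being $O(h_0^{30})$, it vanishes.

If the system has rank $5$, form a solution $B_d$ from the minors of five independent equations. Some $p\mid d$ fails to divide one of these minors. Modulo that prime, $B_d$ is a nonzero multiple of $B$, so $B_d$ is nonsingular. If the system has smaller rank, there are two independent solutions with entries $O(h_0^{20})$. One of them, or their sum, has rank at least $2$.
\end{proof}

We now fix $h$ and $W$ as in Proposition \ref{prop:dir}, and put $T=H/(hK^2)$. If $h=h_1$, then $T=1$, and we set $\cT=\{1\}$.

If $h=h_0$, we first delete from $W$ the zeros of the forms $w^TB_dw$ given by Lemma \ref{lem:lift}. This removes $O(h^2q^\epsilon)$ elements, so \eqref{eq:sigma} survives. Call a prime in $(T/2,T]$ \emph{special} if it divides a nonzero integer $\ip\xi w$, where $w\in W$ and $\xi\in\Z^3$ is primitive with a nonzero multiple in $\cN(w)$ of length at most $R$. By \eqref{eq:lines} and \eqref{eq:num}, each $w$ has $\ll1+R^2/q+R^3/q^2\ll h^2$ such $\xi$. Since $T\ge q^{1/5}$, there are $O(h^5)=O(q^{5/39})$ special primes. Let $\cT$ consist of the primes in $(T/2,T]$ that are not special and do not divide $q$.

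In both cases $|W|\gtrsim h^3$ and $|\cT|\gtrsim T$. Our set of directions is
\[ \cU=\{tw:t\in\cT,\ w\in W\}. \]

\section{Averaging over the Directions}\label{sec:avg}

Write $\E$ for the average over $u=tw$ and $u'=t'w'$ in $\cU$. This section proves the following estimate.

\begin{thm}\label{thm:energy}
We have $\E\,Z(u,u')\lesssim H^6q^{-1-1/4000}$.
\end{thm}

If $t\ne t'$, then $U=(u,u')$ and $G\lesssim1$. If $t=t'$, which happens with frequency $\lesssim1/T$, then $U=(w,w')$ and $T\ll G\lesssim T$. In particular $\E\,G\lesssim1$. We treat the other terms of Proposition \ref{prop:pair} in three lemmas.

\begin{lem}\label{lem:Y3}
We have $\E\,Y_3\lesssim H^{11/6}$.
\end{lem}

\begin{proof}
Let $r=3$. The lattice $\Z^6\cap\Gamma^\perp$ has rank $2$ and determinant at most $\det\Gamma$.

Suppose that $h=h_1$. If $\det\Gamma\le D$, then $(w,w')$ is orthogonal to one of $O(D^3)$ nonzero integer vectors of length $O(D^{1/2})$. This has frequency $\lesssim D^3/H$. Hence
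\[ \E\,Y_3\lesssim H^2\max_DD^{-1/2}\min(1,D^3/H)=H^{11/6}. \]

Suppose that $h=h_0$. The pairs with $t=t'$ contribute $\lesssim H^2T^{-1/2}$. For $t\ne t'$ we claim that $\det\Gamma\gg T/h$. If $(w,0)$ lies in the span of $\Gamma$, then $\Gamma$ has index $q$ in its saturation, because $F((w,0),U)$ is a unit modulo $q$. Otherwise some vector $(n_1,n_2)$ in a reduced basis of $\Z^6\cap\Gamma^\perp$ has $\ip{n_1}w\ne0$. Orthogonality to $U$ gives $t'\mid\ip{n_1}w$, so $\det\Gamma\gg|n_1|\gg T/h$. Thus $\E\,Y_3\lesssim H^{3/2}h_0\le H^{11/6}$.
\end{proof}

\begin{lem}\label{lem:Y4}
We have $\E(Y_4+Y_4')\lesssim Z_0q^{-1/1500}$.
\end{lem}

\begin{proof}
Let $r=4$ and $e<q$, and write $n=(n_1,n_2)$. By \eqref{eq:n}, we have $n_1\in\cN(w)$ and $n_2\in\cN(w')$. Moreover $\ip{n_1}w$ and $\ip{n_2}{w'}$ are nonzero, and
\[ t\ip{n_1}w+t'\ip{n_2}{w'}=0. \]
If $t=t'$, then $|n|\ge\sigma(w,w')$. If $t\ne t'$, then $t'\mid\ip{n_1}w$ and $t\mid\ip{n_2}{w'}$. These primes are not special. So either $|n|>R$, or $n_1/t'\in\cN(w)$ and $n_2/t\in\cN(w')$, in which case $|n|\gg T\sigma(w,w')$. Using the size of $G$ in the two cases, and then \eqref{eq:sigma}, we find
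\[ \E\,Y_4\lesssim\Bigl(\frac{H^5}R\Bigr)^{2/3}+\E\Bigl(\frac{H^5}{T\sigma(w,w')}\Bigr)^{2/3}\lesssim\Bigl(\frac{H^5}R\Bigr)^{2/3}=Z_0q^{-1/1500}. \]

Now consider $Y_4'$. If $h=h_0$ and $t\ne t'$, the same divisibility applied to $n^*$ gives $|n|\ge|n^*|\gg T/h$. The pairs with $t=t'$ contribute $\lesssim H^{20/3}T^{-4/3}/q$. Thus
\[ \E\,Y_4'\lesssim H^{20/3}(h/T)^{4/3}/q\lesssim Z_0(h_0^4/H)^{2/3}\le Z_0q^{-1/20}. \]
If $h=h_1$, the last part of Proposition \ref{prop:dir} gives $|n|\gtrsim H^2q^{1/30}$ or $|n^*|\gtrsim H$. Either way $Y_4'\lesssim Z_0q^{-1/90}$.
\end{proof}

\begin{lem}\label{lem:D}
We have $\E\,\cD\lesssim H^{15/8}+H^2/h_0$.
\end{lem}

\begin{proof}
For each pair with $\cD>0$, choose $\Sigma$ attaining the maximum in \eqref{eq:D}, and a solution $(x,x')\in\Sigma$. Put $d=d(\Sigma)$ and $d_1=d/(d,\Delta(x,w))\ge d/K$. We may restrict to fixed $d,d_1$ and to a dyadic range $D\le\det\Sigma<2D$.

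Write a basis of $\Sigma$ as the columns of a $6\times3$ matrix, with upper block $M$ and lower block $M'$. Its $3\times3$ minors are less than $2D$ in absolute value, and
\begin{equation}\label{eq:sim}
Q(u)\,M'^TBM'\equiv Q(u')\,M^TBM\pmod d.
\end{equation}
Both $M$ and $M'$ are invertible modulo every $p\mid d_1$. Indeed, suppose that the reduction of $\Sigma$ contained $(y,0)$ with $y\ne0$. Then $y$ would be isotropic for $Q$ and orthogonal to $u$ and $x$, forcing $p\mid\Delta(x,w)$. A vector $(0,y')$ would likewise force $p\mid\Delta(x',w')$, which is the same condition by \eqref{eq:coll}.

\medskip\noindent\emph{Case 1: $h=h_1$.} We may assume that $Dq/d\le H^{9/8}$, since otherwise $\cD\le H^{15/8}$. As $H\le q^{1/3}$, this gives $d_1>8D^2$. So $\Sigma$ is determined by its reductions modulo the primes $p\mid d_1$: two Pl\"ucker vectors of length less than $2D$ that are proportional modulo $d_1$ are proportional.

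Let $\lambda_i$ be the minima of $\Sigma$, fixed up to a factor $2$. Let $(y_1,y_1')$ and $(y_2,y_2')$ be the first two vectors of a reduced basis. Modulo $p\mid d_1$, the Gram matrix of $y_1',y_2'$ is $\mu=Q(u')/Q(u)$ times that of $y_1,y_2$. The latter is nonzero, because $y_1,y_2$ are independent modulo $p$. So the two vectors determine $\mu$ modulo $p$. In a nonsingular quadratic space of dimension $6$, a totally isotropic plane lies in at most two totally isotropic $3$-spaces. Hence the two vectors determine $\Sigma$ in $\lesssim1$ ways.

Given $y_1,y_1',y_2$, the vector $y_2'$ satisfies a nonzero congruence of degree at most $2$ modulo each $p\mid d_1$. If $Q(y_1)\not\equiv0$, use
\[ Q(y_1)Q(y_2')\equiv Q(y_2)Q(y_1'). \]
Otherwise, if $B(y_1,y_2)\not\equiv0$, use
\[ B(y_1,y_2)Q(y_2')\equiv Q(y_2)B(y_1',y_2'). \]
In the remaining case use $B(y_1',y_2')\equiv0$. By Lemma \ref{lem:SZ}, the number of lattices $\Sigma$, over all pairs $(u,u')$, is $\lesssim\lambda_1^6\lambda_2^5\ll D^{11/3}$. Each contains $O(H^3/D)$ vectors $(w,w')$, since $\lambda_3\le4H$. The contribution to $\E\,\cD$ is therefore
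\[ \lesssim H^{-6}D^{11/3}(H^3/D)^2=D^{5/3}\le H^{15/8}. \]

\medskip\noindent\emph{Case 2: $h=h_0$ and $t\ne t'$.} We show that the contribution is $\lesssim H^3T^{-3/2}\lesssim(Hh_0)^{3/2}\le H^{15/8}$. We may assume that $D\le T^{3/2}$ and $d_1>1$. Since $(tw,t'w')$ is a primitive vector of $\Sigma$, we have $\det M=tk$ and $\det M'=t'k'$, with nonzero integers $k,k'\ll D/T$ coprime to $d_1$. Taking determinants in \eqref{eq:sim} gives
\[ k'^2t^4Q(w)^3\equiv k^2t'^4Q(w')^3\pmod{d_1}. \]
For given $w,w',t,k,k'$ there are $\lesssim1+T/d$ values of $t'$. So the contribution is
\[ \lesssim\frac{D^2}{T^2}\Bigl(\frac1T+\frac1d\Bigr)\frac{H^3d}{Dq}\ll\frac{H^3D}{T^3}\le H^3T^{-3/2}. \]

\medskip\noindent\emph{Case 3: $h=h_0$ and $t=t'$.} Pairs with $Dq/d>h^2$ contribute $\lesssim H^3/(Th^2)\lesssim H^2/h$. So assume that $Dq/d\le h^2$, whence $D\le h^2$ and $d_1\ge h^{37}/K$. Fix $t$ and $w$. It is enough to show that there are $\lesssim hD^{2/3}$ possible $w'$, for then the contribution is
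\[ \lesssim\frac1T\cdot\frac{hD^{2/3}}{h^3}\cdot\frac{H^3}D\lesssim\frac{H^2}h. \]

To each $w'$ attach the rational matrix $g=M'M^{-1}$. By \eqref{eq:sim}, it multiplies $Q$ by $Q(w')/Q(w)$ modulo $d_1$. Among these matrices choose a maximal sequence $g_1,g_2,\dots$ with $\tr(g_i^{-1}g_j)=0$ for $i<j$. Its members are linearly independent, so there are at most nine. Every $g$ has $\tr(g_i^{-1}g)\ne0$ for some $i$. Fix $i$, and let $w_i$ and $M_i'$ be the vector and lower block belonging to $g_i$.

Let $z^3-c_1z^2+c_2z-c_3$ be the characteristic polynomial of $f=g_i^{-1}g$. Up to sign, every minor of $g$ is a Pl\"ucker coordinate of $\Sigma$ divided by $\det M$. The analogous statement holds for $g_i^{-1}$ and $\det M_i'$. Therefore $c_j=C_j/C_0$, where $C_0=\det M\det M_i'$ and all the $C_j$ are integers of size $O(D^2)$.

Modulo $d_1$ we have $f^TBf\equiv\mu B$, with $\mu=Q(w')/Q(w_i)$. This gives
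\[ c_3^2\equiv\mu^3,\qquad c_2=c_3\tr(f^{-1})\equiv c_1c_3/\mu, \]
and hence $c_2^2\equiv\mu c_1^2$ and $c_2^3\equiv c_3c_1^3$. The integer $C_0C_2^3-C_3C_1^3$ is thus divisible by $d_1$. It is $O(h^{16})$, so it vanishes. Consequently $\rho=c_2/c_1$ is a rational number with
\[ \rho^3=c_3=\det g/\det g_i. \]

In particular $\rho$ has height $O(D^{2/3})$. Also $\det g$ has height less than $2D$ and lies in a fixed class of $\Q^\times$ modulo cubes. The class determines the cubefree parts of its numerator and denominator in $\lesssim1$ ways. So there are $\lesssim D^{2/3}$ possible values of $\det g$, and hence of $\rho$.

Write $\rho=a/s$ in lowest terms, and put $d_2=d_1/(d_1,C_1)\ge h^{31}$. Then $\mu\equiv\rho^2\pmod{d_2}$, so $d_2\mid\tr(BN)$ for
\[ N=s^2w'w'^T-a^2w_iw_i^T,\qquad\|N\|\ll D^{4/3}h^2\le h^{14/3}. \]
Lemma \ref{lem:lift} gives $w'^TB_{d_2}w'=\rho^2\,w_i^TB_{d_2}w_i$. The right side is nonzero by our choice of $W$. For each $i,\rho,d_2$, Lemma \ref{lem:rep} leaves $\lesssim h$ vectors $w'$, as required.
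\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
We have $H^{15/8}\le Z_0q^{-1/800}$. With \eqref{eq:num}, Lemma \ref{lem:D} therefore gives $J^3\E\,\cD\lesssim Z_0/J$. Also $Z_0^{4/5}\le Z_0/J$. Insert these bounds and Lemmas \ref{lem:Y3} and \ref{lem:Y4} into Proposition \ref{prop:pair}.
\end{proof}

\section{Character Sums and Small Zeros}\label{sec:proofs}

We use Weil's bound in the following form \cite[Chapter II]{Schmidt}. Let $\psi$ be a nontrivial multiplicative character of a finite field $\F$, and let $P\in\F[z]$ have $j$ distinct roots, at least one of them simple. Then $\sum_z\psi(P(z))$, and each of its twists by an additive character, is $O_j(|\F|^{1/2})$. The next lemma is the moment estimate used for binary forms in \cite{Chang,HB16}.

\begin{lem}\label{lem:moment}
For every positive integer $k$,
\[ \sum_{\beta,\gamma\bmod q}\Bigl|\sum_{s=1}^K\chi(s^2+2\beta s+\gamma)\Bigr|^{2k}\ll_{k,\epsilon}q^2K^k+q^{1+\epsilon}K^{2k}. \]
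\end{lem}

\begin{proof}
Expand the power as a sum over $s_1,\dots,s_{2k}$. The sum over $\beta,\gamma$ factors over the primes $p$. Let $\chi_p$ be the local factor of $\chi$, and put
\[ P(z)=\prod_{i\le k}(z+s_i)\prod_{i>k}(z+s_i)^{p-2}. \]
Sorting monic quadratics by their roots shows that the factor at $p$ is
\[ \frac12\Bigl(\sum_{z\in\F_p}\chi_p(P(z))\Bigr)^2+\frac12\sum_{z\in\F_{p^2}}\chi_p\bigl(N_{\F_{p^2}/\F_p}P(z)\bigr). \]
This is $O_k(p)$ if some $s_i$ differs modulo $p$ from all the others, and it is always at most $p^2$ in absolute value. There are $O_k(K^k)$ tuples in which every integer is repeated, and each contributes at most $q^2$. A tuple in which $s_i$ is not repeated contributes $\ll q^{1+\epsilon}\prod_{j\ne i}(q,s_i-s_j)$. Summing over the tuples proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Denote the sum by $S$. If $(Q(w),q)=1$, then $\Delta(x,w)$ is a nonzero polynomial in $x$ modulo each $p$. By Lemma \ref{lem:SZ}, we have $(\Delta(x,w),q)\le K$ for all but $O(H^3q^\epsilon/K)$ points $x\in\cB(H)$.

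Suppose first that $H>q^{3/5}$. Take $w\in W_0(K)$, and average $S$ over the shifts $x\mapsto x+sw$ with $1\le s\le H/K^2$. This costs $O(H^3/K)$. When $(\Delta(x,w),q)\le K$, completion and Weil's bound show that the average of $\chi(Q(x+sw))$ over $s$ is $\lesssim q^{-1/2}+q^{1/2}/H$. The theorem follows in this range.

Now let $H\le q^{3/5}$, and take $\cU$ from Section \ref{sec:dir}. For $u=tw\in\cU$, the map $x\mapsto x\times w$ sends $\cB(H)$ into a disc of radius $\rho\ll H|w|$, in an integer lattice of rank $2$ and determinant $|w|$. Its fibres have size $O(H/|w|)$. The disc contains $\ll\rho/j+\rho^2/(j^2|w|)$ nonzero points divisible by $j$. Summing over $K<j\le\rho$, we see that all but $O(H^3q^\epsilon/K)$ points of $\cB(H)$ are admissible for $u$.

Let $I(\beta,\gamma)$ count the pairs $(x,u)$, with $u\in\cU$ and $x$ admissible for $u$, such that
\[ B(x,u)\equiv\beta Q(u),\qquad Q(x)\equiv\gamma Q(u)\pmod q. \]
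Average $S$ over the shifts $x\mapsto x+su$ with $1\le s\le K$ and $u\in\cU$. Since $|u|\ll H/K^2$, we obtain
\[ |S|\le\frac1{K|\cU|}\sum_{\beta,\gamma}I(\beta,\gamma)\Bigl|\sum_{s=1}^K\chi(s^2+2\beta s+\gamma)\Bigr|+O\Bigl(\frac{H^3q^\epsilon}K\Bigr). \]
Clearly $\sum I\ll|\cU|H^3$. By Theorem \ref{thm:energy},
\[ \sum I^2=\sum_{u,u'\in\cU}Z(u,u')\lesssim|\cU|^2H^6q^{-1-1/4000}. \]
Take $k=\lceil2/\kappa\rceil$, so that $K^k\ge q$. H\"older's inequality and Lemma \ref{lem:moment} bound the first term in our estimate for $|S|$ by
\[ \ll\frac1{K|\cU|}\Bigl(\sum I\Bigr)^{1-1/k}\Bigl(\sum I^2\Bigr)^{1/2k}\bigl(q^{1+\epsilon}K^{2k}\bigr)^{1/2k}\ll H^3\bigl(K^Cq^{-1/4000}\bigr)^{1/2k}. \]
Here $C$ does not depend on $\kappa$. Choosing $\kappa$ small enough, and in particular less than $1/(8000C)$, gives a fixed power saving.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
If $q=q_0^2q_1$ with $q_1$ squarefree, then $m(Q,q)\le q_0\,m(Q,q_1)$. So we may assume that $q$ is squarefree and large. Let $Q^*(a)=-a^T\operatorname{adj}(B)\,a$, whose determinant is coprime to $q$, and put $H=q^{10/41}$. We have
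\begin{equation}\label{eq:detect}
\sum_{a\in\cB(H)}\prod_{p\mid q}\Bigl(1+\Bigl(\frac{Q^*(a)}p\Bigr)\Bigr)=\sum_{d\mid q}S_d,\qquad S_d=\sum_{a\in\cB(H)}\Bigl(\frac{Q^*(a)}d\Bigr).
\end{equation}
Let $\alpha(d)$ be the mean of the last Jacobi symbol over $a\bmod d$. It is multiplicative in $d$, and diagonalizing $Q^*$ gives $\alpha(p)=\pm(p-1)/p^2$.

For $d\le H^{1/2}$ we have $S_d=8H^3\alpha(d)+O(H^2d)$. For larger $d$, Theorem \ref{thm:char} gives $S_d\ll H^{3-\delta/2}$, where we may suppose that $\delta\le1$. Thus \eqref{eq:detect} equals
\[ 8H^3\prod_{p\mid q}(1+\alpha(p))+O(H^{3-\delta/2}q^\epsilon)\gg\frac{H^3}{\log q}. \]
The point $a=0$ contributes only $1$. So there is a nonzero $a\in\cB(H)$ such that $Q^*(a)$ is a square, possibly zero, modulo every $p$.

Write $a=ca_0$ with $c\ge1$ and $a_0$ primitive. The lattice $\Z^3\cap a_0^\perp$ has determinant $|a_0|$, and any basis $y_1,y_2$ of it satisfies
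\[ B(y_1,y_2)^2-Q(y_1)Q(y_2)=Q^*(a_0). \]
If $p\nmid c$, this discriminant is a square modulo $p$, so $Q$ vanishes modulo $p$ on a sublattice of index $p$. If $p\mid c$, we use the multiples of $p$, which have index $p^2$. The intersection of these sublattices has rank $2$ and determinant at most $qc|a_0|\ll qH$, and $q\mid Q(x)$ at each of its points. By Minkowski's theorem, it contains a nonzero vector of length $\ll(qH)^{1/2}=q^{51/82}$.
\end{proof}

\section{Open questions}\label{sec:open}

The bound $m(Q,q)\ll q^{1/2+\epsilon}$ remains open. Since only $H^6$ pairs $(x,u)$ are available, the natural limit of the amplification used here is $H=q^{1/6+\epsilon}$, which would give the exponent $7/12+\epsilon$. Reaching it would require an essentially sharp count for \eqref{eq:coll}. The exponent $10/41$ arises from the three inequalities \eqref{eq:num}, and we do not expect it to be optimal.

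One may also ask whether Theorem \ref{thm:char} holds for cubes with an arbitrary centre. Section \ref{sec:pair} relies on the homogeneity of \eqref{eq:coll} in $(x,x')$, so it does not apply to them as it stands.

\end{document}
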